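\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prob}[teo]{Problem}
\newtheorem{defi}[teo]{Definition}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\End}{{\rm End}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\av}{{\rm av}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\title{A point without complex multiplication\\ generates almost all of $J(N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
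\setcounter{tocdepth}{1}
\maketitle

\tableofcontents

\section{Introduction.}

The subject of this article is the position of one fixed algebraic point in the Jacobians of the modular curves of growing level.

Let $X(N)$ be the compactification of $\Gamma(N)\backslash\HH$. We use the model over $\QQ$ whose functions are those with rational Fourier coefficients at $\infty$; see \cite[Ch.~6 and 7]{Shimura}. Let $J(N)$ be its Jacobian and let
\[
\iota\colon X(N)\to J(N),\qquad \iota(y)=[y-\infty].
\]
A point of $\HH$ and its image in $X(N)$ are denoted by the same letter. We identify $S_2(\Gamma(N))$ with the space of invariant differentials on $J(N)$.

We fix $\tau\in\HH$ such that $j(\tau)$ is the invariant of an elliptic curve $E$, defined over a number field $K\subset\Qb\subset\CC$ and \emph{without complex multiplication}.

\begin{defi}[Defect]
Let $Z_N$ be the neutral component of the Zariski closure of the cyclic group $\ZZ\cdot\iota(\tau)$ in $J(N)$. The \emph{defect} of $\tau$ at level $N$ is the codimension of $Z_N$. It is also the dimension of the space
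\[
W_N\subseteq S_2(\Gamma(N))
\]
of the differentials whose restriction to $Z_N$ is zero.
\end{defi}

Thus $J(N)/Z_N$ is the largest quotient of $J(N)$ in which $\iota(\tau)$ is torsion.

\subsection{The specialisation problem in the modular tower.}

At a point with transcendental invariant the defect would be zero at every level. The problem is to decide how much of this survives at an algebraic point.

\begin{prob}\label{problem}
Let $S$ be a finite set of primes. Is the defect of $\tau$ bounded as $N$ runs through the integers whose prime factors lie in $S$?
\end{prob}

For a fixed level, the theorem of Manin and Demjanenko \cite[\S5.2]{SerreMW} shows that the defect vanishes once the height of $j(\tau)$ is large enough. The threshold depends on $N$, so this says nothing about a fixed $\tau$. The work closest to Problem~\ref{problem} is the following.
\begin{itemize}
\item Harris \cite{Harris1} used modular points of this kind to produce Mordell--Weil groups of unbounded rank in towers of division fields. Wuthrich \cite{Wuthrich} studied the points obtained on a curve over $\QQ$ from its own isogeny class. Under mild assumptions he proved that they have infinite order, and he determined the rank of the group they generate.
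\item Breuer \cite{Breuer}, Buium and Poonen \cite{BP} and Baldi \cite{Baldi} proved independence results for the image of an isogeny class in a given elliptic curve. For CM points one has the theorems of Cornut \cite{Cornut}, Vatsal \cite{Vatsal}, and Pila and Tsimerman \cite{PT}.
\item The analogous question for modular units was considered by Kubert and Lang \cite{KL} for Tate curves, and by Harris \cite{Harris2}.
\end{itemize}
In these results the target group is fixed while the level grows. In Problem~\ref{problem} infinitely many abelian varieties have to be treated at once, because new factors appear at each stage of the tower. As far as we know, the problem was open even when $S$ has one element.

We answer it affirmatively. In fact $S$ may be any set of primes other than the set of all primes.

\subsection{Notions related to heights.}

Let $\alpha\in\End(J(N)_{\Qb})\otimes\QQ$ be symmetric, that is, fixed by the Rosati involution $\dagger$. It determines a symmetric $\QQ$-line bundle $L_\alpha$ on $J(N)$, with $L_1$ in the class of the theta divisor. We denote by $h_\alpha(y)$ the N\'eron--Tate height of $\iota(y)$ with respect to $L_\alpha$, and by $\tr(\alpha)$ the trace of $\alpha$ on $S_2(\Gamma(N))$. We write $\alpha\geq0$ if $\alpha$ is symmetric with nonnegative eigenvalues. In this case $h_\alpha\geq0$.

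For $M\mid N$, let $\av_M$ be the symmetric idempotent obtained by averaging over $\Gamma(M)/\Gamma(N)$.

\begin{defi}
Let $m\mid N$. We say that $\alpha$ is \emph{$m$-primitive} if $\alpha\cdot\av_{N/\ell}=0$ for every prime $\ell$ dividing $N/m$.
\end{defi}

\subsection{Main theorems.}

Our first result is a lower bound for heights. It holds in every direction of the Jacobian that does not come from a lower level.

\begin{teo}[Growth of heights]\label{Theorem1}
Let $p$ be a prime and let $m\geq1$ be prime to $p$. There exist $c>0$ and $N_1$, depending only on $\tau$, $m$ and $p$, with the following property. For every multiple $N\geq N_1$ of $m$ which is prime to $p$, and every $m$-primitive $\alpha\geq0$ in $\End(J(N)_{\Qb})\otimes\QQ$, we have
\[
\sum_{y}h_\alpha(y)\ \geq\ c\cdot\tr(\alpha)\cdot\log N,
\]
where $y$ runs through the image of $\Gamma(m)\tau$ in $X(N)$.
\end{teo}

From it we deduce the solution of Problem~\ref{problem}.

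\begin{teo}[Bounded defect]\label{Theorem2}
Let $p$ be a prime. There is a finite dimensional space $W$ of cusp forms such that $W_N\subseteq W$ for every $N$ prime to $p$. In particular, for all such $N$,
\[
\dim Z_N\geq\dim J(N)-\dim W.
\]
\end{teo}

For a newform $f$ of weight two and level $N$, let $A_f$ be the corresponding quotient of $J_1(N)$. We embed $X_1(N)$ and $X_0(N)$ in their Jacobians by means of a rational cusp.

\begin{cor}\label{corollary}
Let $p$ be a prime.
\begin{enumerate}
\item\label{cor1} For all but finitely many newforms $f$ of weight two and of level $N$ prime to $p$, and for every point $Q$ of order $N$ on $E$, the image of $(E,Q)$ in $A_f$ has infinite order.
\item\label{cor2} For every $N$ prime to $p$, every point $Q$ of order $N$ on $E$ and every cyclic subgroup $C\subset E$ of order $N$,
\begin{align*}
{\rm rank}\ J_1(N)(K(Q))&\geq\dim J_1(N)-\dim W,\\
{\rm rank}\ J_0(N)(K(C))&\geq\dim J_0(N)-\dim W.
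\end{align*}
\end{enumerate}
\end{cor}

For instance, through the modular parametrisations, the single curve $E$ provides an explicit point of infinite order on all but finitely many elliptic curves over $\QQ$ of odd conductor.

\subsubsection{On the auxiliary prime.}
The prime $p$ supplies a Hecke operator of bounded degree. We do not prove that the defect is bounded over all levels simultaneously. Theorem~\ref{Theorem2} shows that if it tends to infinity along a sequence of levels, then every prime divides all but finitely many terms of that sequence.

\subsection{Plan of the article.}
In Section~\ref{deduction} we derive Theorem~\ref{Theorem2} and its corollary from Theorem~\ref{Theorem1}, using the size of the Galois orbit of $\tau$. Section~\ref{review} recalls the canonical measures attached to $\alpha$ at the places of $\QQ$. The rest of the article proves Theorem~\ref{Theorem1}.
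\begin{itemize}
\item Section~\ref{arch} shows that the Archimedean measure has a long tail in the cusps. We use an inequality for multiplicative functions from \cite{HT}. Multiplicativity was used in the opposite direction, to bound the mass in the cusp from above, by Soundararajan \cite{Sound}.
\item Section~\ref{finite} shows that the measures at the finite places have little mass near $\tau$. We adapt to Berkovich curves the Hecke recurrence argument of Rudnick and Sarnak \cite{RS} and Lindenstrauss \cite{Lind}.
\item Section~\ref{conclusion} combines the two estimates in the Mahler formula.
\end{itemize}

\section{From heights to Zariski closures.}\label{deduction}

In this section we assume Theorem~\ref{Theorem1}. We use freely the theorem of Manin and Drinfeld, by which $\iota$ maps the cusps to torsion points.

\subsection{The Galois orbit of $\tau$.}

The substitution $f(z)\mapsto f(Nz)$ identifies $X(N)$, over $\QQ$, with a quotient of $X_1(N^2)$, in the model for which $\infty$ is rational. This gives the usual Hecke operators $T_n$ and diamond operators $\langle n\rangle$ on $J(N)$, for $n$ prime to $N$. The diamond operators are induced by elements of $\SL_2(\ZZ)$.

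\begin{lem}\label{metabelian}
The second derived subgroup of $\Gal(\Qb/\QQ)$ acts trivially on $\End(J(N)_{\Qb})$, for every $N$.
\end{lem}
\begin{proof}
Over $\Qb_\ell$, the Tate module of $J(N)$ is a sum of two dimensional representations $\rho_i$ attached to newforms. By \cite[\S4]{Ribet}, each of them either is irreducible on every open subgroup, or is induced from a character of a subgroup of index two.

Let $H$ be an open normal subgroup which fixes all the endomorphisms. The endomorphism ring embeds equivariantly in $\bigoplus_{i,j}\Hom_H(\rho_i,\rho_j)$. If $\rho_i$ or $\rho_j$ is of the first kind, the corresponding summand has dimension at most one, and the Galois group acts on it by a character. If both are of the second kind, the second derived subgroup acts trivially on both.
\end{proof}

\begin{lem}\label{orbit}
There is an integer $m$ prime to $p$ such that, for all $N$ prime to $p$ and all $\gamma\in\Gamma(m)$, the image of $\iota(\gamma\tau)$ in $J(N)/Z_N$ is torsion.
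\end{lem}
\begin{proof}
By Serre's theorem \cite{Serre72}, the action of $\Gal(\Qb/K)$ on the torsion of $E$ has open image in $\GL_2(\widehat\ZZ)$. The closed derived subgroup of an open subgroup of $\GL_2(\widehat\ZZ)$, or of $\SL_2(\widehat\ZZ)$, is open in $\SL_2(\widehat\ZZ)$. So the image of the closed second derived subgroup $\mathcal G$ of $\Gal(\Qb/K)$ contains a principal congruence subgroup of $\SL_2(\widehat\ZZ)$. Let $m$ be the prime-to-$p$ part of its level.

Given $\gamma\in\Gamma(m)$, choose $\sigma\in\mathcal G$ which acts by $\gamma$ on the basis $(\tau/N,1/N)$ of $E[N]$. It fixes the roots of unity, so the modular interpretation gives $\sigma(\tau)=\gamma\tau$ in $X(N)$. By Lemma~\ref{metabelian}, $\sigma$ preserves every abelian subvariety of $J(N)$. A nonzero multiple of $\iota(\tau)$ lies in $Z_N$, hence the same multiple of $\iota(\gamma\tau)$ does.
\end{proof}

\subsection{Proof of Theorem~\ref{Theorem2}.}

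For $M\mid N$ the map $J(N)\to J(M)$ sends $Z_N$ onto $Z_M$. Hence
\begin{equation}\label{compatible}
W_M=W_N\cap S_2(\Gamma(M)).
\end{equation}
It is therefore enough to consider multiples $N$ of the integer $m$ of Lemma~\ref{orbit}. Let $N_1>m$ be given by Theorem~\ref{Theorem1}, and suppose $N\geq N_1$.

Let $\eta$ be the symmetric idempotent whose kernel, up to isogeny, is $Z_N$. For $\gamma\in\Gamma(m)$ we have $\gamma\cdot\iota(\tau)=\iota(\gamma\tau)-\iota(\gamma\infty)$, so Lemma~\ref{orbit} shows that $\gamma Z_N=Z_N$. Since $\gamma^\dagger=\gamma^{-1}$, it follows that $\eta$ commutes with $\Gamma(m)$. Consequently
\[
\alpha=\eta\prod_{\ell\mid N/m}(1-\av_{N/\ell})
\]
is an $m$-primitive symmetric idempotent. By Lemma~\ref{orbit} again, $h_\alpha$ vanishes on $\Gamma(m)\tau$. Theorem~\ref{Theorem1} forces $\tr(\alpha)=0$, that is, $\alpha=0$. In view of \eqref{compatible}, this gives
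\[
W_N=\sum_{\ell\mid N/m}W_{N/\ell}.
\]
By induction, we may take for $W$ the sum of the $W_M$ with $M<N_1$.\qed

\begin{proof}[Proof of Corollary~\ref{corollary}]
The point $(E,Q)$ is the image of $\gamma\tau$ for some $\gamma\in\SL_2(\ZZ)$. Suppose that it is torsion in a quotient $A$ of $J_1(N)$. Then $f|\gamma\in W_N$ for every form $f$ coming from $A$. In particular $\dim A\leq\dim W$, and $f$ belongs to the span of the $\SL_2(\ZZ)$-translates of $W$. This span has finite dimension, and distinct newforms are linearly independent. This proves \eqref{cor1}.

Over $\QQ$, the Jacobian $J_1(N)$ is isogenous to a product of varieties $A_f$, and each $\End_\QQ(A_f)\otimes\QQ$ contains a field of degree $\dim A_f$. A factor in which $(E,Q)$ has infinite order therefore has rank at least $\dim A_f$ over $K(Q)$. The other factors have total dimension at most $\dim W$. The same argument applies to $J_0(N)$, and \eqref{cor2} follows.
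\end{proof}

\section{Review of canonical measures.}\label{review}

\subsection{Standard properties.}

For each place $v$ of $\QQ$ we fix an embedding $\Qb\to\CC_v$. For a curve $Y$ over $\Qb$, let $Y_v$ be the associated analytic space over $\CC_v$, in the sense of Berkovich if $v$ is finite.

The bundle $L_\alpha$ carries a canonical metric at each place \cite{Zhang95}. Let $\varphi\colon Y\to J(N)$ be a morphism from a smooth projective curve. We denote by $\mu_v(\varphi,\alpha)$ the curvature of $\varphi^*L_\alpha$, which is a measure on $Y_v$ \cite{CL}. We need the following facts.

\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} The measure $\mu_v(\varphi,\alpha)$ is linear in $\alpha$, and positive if $\alpha\geq0$. Its total mass is $\deg\varphi^*L_\alpha$. For $\varphi=\iota$ this is $\tr(\alpha)$.

\item\label{M2} It is unchanged when a constant is added to $\varphi$, and $\mu_v(\beta\varphi,\alpha)=\mu_v(\varphi,\beta^\dagger\alpha\beta)$ for every endomorphism $\beta$. By the theorem of the cube it is quadratic in $\varphi$. Hence, for $\alpha\geq0$,
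\[
\mu_v(\varphi_1+\dots+\varphi_n,\alpha)\leq n\sum_{i=1}^n\mu_v(\varphi_i,\alpha),
\]
the difference being $\sum_{i<k}\mu_v(\varphi_i-\varphi_k,\alpha)$.

\item\label{M3} If $\pi\colon Y'\to Y$ is finite and $F$ is continuous on $Y'_v$, then
\[
\int F\,d\mu_v(\varphi\pi,\alpha)=\int\pi_*F\,d\mu_v(\varphi,\alpha),
\]
where $\pi_*F$ is the sum of $F$ over the fibres, with multiplicities.

\item\label{M4} If $(\omega_k)$ is an orthonormal basis of holomorphic differentials on $X(N)$ with $\alpha^*\omega_k=\alpha_k\omega_k$, then $\mu_\infty(\iota,\alpha)=\frac{i}{2}\sum_k\alpha_k\,\omega_k\wedge\overline{\omega}_k$.

\item\label{M5} Let $v$ be finite, $\alpha\geq0$ and $N\geq7$, so that the genus is at least two. Then $\mu_v(\iota,\alpha)$ gives no mass to the set of points which have a neighbourhood isomorphic to an open disc. Indeed it is bounded by a multiple of $\mu_v(\iota,1)$. The latter is proportional to Zhang's admissible measure and is supported on the minimal skeleton (\cite{Zhang93}, see also \cite[\S6]{Gubler}). The minimal skeleton contains no such point \cite{BPR}.

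\item\label{M6} (Mahler formula, \cite{CT}.) Let $\alpha\geq0$, and let $t$ be a nonzero rational function on $X(N)$. Suppose that both are defined over a finite Galois extension $L$ of $\QQ$. Then the integrals below converge, and
\[
h_\alpha({\rm div}\,t)=\frac1{[L:\QQ]}\sum_{\sigma\in\Gal(L/\QQ)}\ \sum_v\int\log|t^\sigma|_v\,d\mu_v(\iota,\alpha^\sigma),
\]
where $h_\alpha$ is extended to divisors by linearity.
\end{enumerate}

\subsection{Descending to the $j$-line.}

We define
\[
\nu_v(\alpha)=j_*\,\mu_v(\iota,\alpha),
\]
a measure on $\PP^1_v$ of total mass $\tr(\alpha)$. For $\gamma\in\SL_2(\ZZ)$ the maps $\gamma\circ\iota$ and $\iota\circ\gamma$ differ by a constant, and $j\circ\gamma=j$. So \ref{M2} and \ref{M3} give
\begin{equation}\label{invariance}
\nu_v(\gamma\alpha\gamma^{-1})=\nu_v(\alpha).
\end{equation}

\begin{defi}
We call $\beta\geq0$ \emph{balanced} if $\tr(\beta)=1$, and $\beta$ commutes with $\SL_2(\ZZ)$ and with $T_\ell$ for every prime $\ell\nmid N$.
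\end{defi}

\begin{lem}\label{balance}
Let $\alpha\geq0$ be $m$-primitive, of trace one, and defined over a finite Galois extension $L$ of $\QQ$. There is a balanced $m$-primitive $\beta$ such that, for every place $v$,
\[
\nu_v(\beta)=\frac1{[L:\QQ]}\sum_{\sigma\in\Gal(L/\QQ)}\nu_v(\alpha^\sigma).
\]
\end{lem}
\begin{proof}
Let $\beta$ be the average of the $\gamma\alpha^\sigma\gamma^{-1}$, over $\sigma\in\Gal(L/\QQ)$ and $\gamma\in\SL_2(\ZZ/N)$. Then $\beta\geq0$, its trace is one, it commutes with $\SL_2(\ZZ)$, and the formula follows from \eqref{invariance}.

For $M\mid N$ the covering $X(N)\to X(M)$ is defined over $\QQ$, so its group of deck transformations is stable under Galois conjugation. This group is also normalised by $\SL_2(\ZZ)$. Hence $\beta$ is $m$-primitive and, taking $M=1$, it is defined over $\QQ$.

For $\ell\nmid N$, the reduction of $\beta$ modulo $\ell$ thus commutes with Frobenius, with Verschiebung and with the diamond operators. By the Eichler--Shimura relation \cite[Ch.~7]{Shimura} it commutes with $T_\ell$. Reduction of endomorphisms is injective, so $\beta$ commutes with $T_\ell$.
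\end{proof}

\section{The Archimedean place and the mass in the cusp.}\label{arch}

\begin{prop}\label{proparch}
Let $\beta$ be balanced.
\begin{enumerate}
\item\label{arch1} For $a\in\CC$, the integral $\int\log^+|j-a|^{-1}\,d\nu_\infty(\beta)$ is bounded in terms of $a$ alone.
\item\label{arch2} There is $c_1>0$, depending only on $m$, such that
\[
\int\log^+|j|\,d\nu_\infty(\beta)\geq c_1\log N
\]
whenever $\beta$ is $m$-primitive and $N$ is large in terms of $m$.
\end{enumerate}
\end{prop}

We write $z=x+iy$, and let $\cF$ be the standard fundamental domain of $\SL_2(\ZZ)$. We denote by $d(n)$ the number of divisors of $n$, and by $\omega(n)$ its number of prime factors. Implied constants in this section depend at most on $m$ and $\eps$.

\subsection{A lemma on unipotent invariants.}
Let $U=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.

\begin{lem}\label{unipotent}
Let $V$ be a complex representation of $\SL_2(\ZZ/N)$ such that, for every prime $\ell\mid N/m$, no nonzero vector is fixed by $\Gamma(N/\ell)$. For $b\mid N$, let $V_b$ be the subspace fixed by $U^{N/b}$. Then
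\[
\dim V_b\leq 8^{\omega(N)}\,(m/b)^{1/6}\dim V.
\]
\end{lem}
\begin{proof}
We may assume that $V$ is irreducible. It is then a tensor product over the primes dividing $N$. The part of $b$ which is prime to $N/m$ divides $m$. So it suffices to prove the following: in an irreducible representation of $\SL_2(\ZZ/\ell^n)$ which is nontrivial on $\Gamma(\ell^{n-1})$, the invariants of $U^{\ell^{n-k}}$ have relative dimension at most $8\ell^{-k/6}$, for $1\leq k\leq n$.

If $n=1$, the character table of $\SL_2(\ZZ/\ell)$ shows that the representation has dimension at least $(\ell-1)/2$ and that the invariants have dimension at most $2$. This is enough.

If $n\geq2$, put $s=\min(k,\lfloor n/2\rfloor)\geq k/3$. The normal subgroup $\Gamma(\ell^{n-s})/\Gamma(\ell^n)$ is isomorphic to the additive group $\mathfrak{sl}_2(\ZZ/\ell^s)$. It acts through a single orbit of characters, all with the same multiplicity. One of these characters is given by a linear form $\Lambda$ on $\mathfrak{sl}_2(\ZZ/\ell^s)$, and $\Lambda$ is nonzero modulo $\ell$. The relative dimension of the invariants of $U^{\ell^{n-s}}$ is the proportion of the points $(u:w)\in\PP^1(\ZZ/\ell^s)$ at which the quadratic form
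\[
q(u,w)=\Lambda\begin{pmatrix}-uw&u^2\\-w^2&uw\end{pmatrix}
\]
vanishes. The form $q$ is nonzero modulo $\ell$. A lift of it is therefore a product of two primitive linear forms over $\overline\ZZ_\ell$. At a zero of $q$, one of these two forms has valuation at least $s/2$. This leaves at most two possibilities for $(u:w)$ modulo $\ell^{\lceil s/2\rceil}$. The proportion is thus at most $2\ell^{-s/2}\leq2\ell^{-k/6}$.
\end{proof}

\subsection{Reduction to one system of eigenvalues.}

For a prime $\ell\nmid N$ and $r\geq1$, consider the matrices in $\SL_2(\ZZ[1/\ell])$ which are congruent to $1$ modulo $N$ and have denominator exactly $\ell^r$. They form a double coset of $\Gamma(N)$, which is stable under inversion and under conjugation by $\SL_2(\ZZ)$. The associated correspondence $H_{\ell,r}$ is therefore symmetric and commutes with $\SL_2(\ZZ)$. We have
\begin{equation}\label{H1}
H_{\ell,1}+\ell+1=\langle\ell\rangle^{-1}T_\ell^2=T_\ell T_\ell^\dagger.
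\end{equation}

Let $V\subseteq S_2(\Gamma(N))$ be a joint eigenspace of $\beta$ and of all the $H_{\ell,1}$, on which $\beta$ is not zero. It is stable under $\SL_2(\ZZ)$ and under the $T_\ell$. Let $(f_i)$ be an orthogonal basis of $V$ whose elements have the same norm. The measure
\[
\nu_V=\sum_i|f_i(z)|^2\,dx\,dy
\]
on $\HH$ is invariant under $\SL_2(\ZZ)$. We choose the common norm so that $\nu_V(\cF)=1$. By \ref{M4}, the measure $\nu_\infty(\beta)$, viewed on $\cF$, is a convex combination of the $\nu_V$. It is enough to prove Proposition~\ref{proparch} for each $\nu_V$.

\begin{proof}[Proof of Proposition~\ref{proparch}\,\eqref{arch1}]
A compact subset of $\HH$ is covered by finitely many translates of $\cF$, so its mass is bounded independently of $V$ and $N$. The density $\sum|f_i|^2$ is subharmonic. By the mean value inequality it is uniformly bounded on every compact set. On $\cF$, the function $\log^+|j-a|^{-1}$ is integrable for $dx\,dy$ and vanishes for large $y$. The result follows.
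\end{proof}

\subsection{Fourier coefficients.}
From now on $\beta$ is $m$-primitive, so that Lemma~\ref{unipotent} applies to $V$. Write $f_i=\sum_{n\geq1}a_i(n)e^{2\pi inz/N}$ and
\[
w(n)=\frac{N}{4\pi n}\sum_i|a_i(n)|^2.
\]
This does not depend on the choice of the basis. For $Y>0$,
\[
M(Y):=\nu_V\{|x|\leq1/2,\ y\geq Y\}=\sum_nw(n)e^{-4\pi nY/N}.
\]
For $Y\leq1$, an orbit of $\SL_2(\ZZ)$ has $O(1/Y)$ points in this strip \cite[Lemma~2.10]{Iwaniec}, whence $M(Y)\ll1/Y$. Taking $Y=N/X$ we obtain
\begin{equation}\label{upper}
\sum_{n\leq X}w(n)\ll X/N\qquad(X\geq N).
\end{equation}
On the other hand $M(\sqrt3/2)\geq\nu_V(\cF)=1$. The terms with $n>C_0N$ contribute at most $e^{-2\pi(\sqrt3-1)C_0}M(1/2)$ to $M(\sqrt3/2)$. So there is an absolute constant $C_0\geq1$ such that
\begin{equation}\label{lower}
\sum_{n\leq C_0N}w(n)\geq\frac12.
\end{equation}
Put
\[
I=N\sum_{n\leq C_0N}\frac{w(n)}n.
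\]
We have $\int_\cF y\,d\nu_V\geq\int_1^\infty M(Y)\,dY\gg I$, and $\log^+|j|\geq2\pi y-O(1)$ on $\cF$. It therefore remains to prove that $I\gg\log N$ for large $N$.

The $T_\ell$ and the diamond operators are normal and commute, so we may take the $f_i$ to be eigenforms. Let $\lambda_i(n)$ be the eigenvalue of $T_n$. By \eqref{H1} and the Hecke relations, $\theta(n)=|\lambda_i(n)|^2/n$ does not depend on $i$. Set $\theta(n)=0$ if $n$ is not prime to $N$. Then $\theta$ is multiplicative, and $\theta(n)\leq d(n)^2$ by the Ramanujan bound in weight two. We factor every $n$ as $n=n_1n_2$, with $n_1\mid N^\infty$ and $n_2$ prime to $N$. Then
\begin{equation}\label{factor}
w(n)=w(n_1)\,\theta(n_2).
\end{equation}

\begin{lem}\label{smooth}
For $n\mid N^\infty$ with $n\leq C_0N$, and any $\eps>0$, we have
\[
w(n)\ll N^{-1/12+\eps}(I+\log N).
\]
\end{lem}
\begin{proof}
By the theory of newforms \cite[\S4.6]{Miyake}, each $f_i(Nz)$ is a linear combination of forms $g(kz)$, with $k\mid N^2$, for a single newform $g$. So the function $a_i(n)/\sqrt n$ is the Dirichlet convolution of $a_g(n)/\sqrt n$ with a function $u$ supported on the divisors of $N^2$. Both $a_g(n)/\sqrt n$ and its Dirichlet inverse are bounded by $d(n)$. Expressing $u$ by means of this inverse, we find
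\[
\frac{|a_i(n)|}{\sqrt n}\leq d(n)^3\sum_{k\mid(n,N^2)}\frac{|a_i(k)|}{\sqrt k}.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{old}
w(n)\leq d(n)^7\sum_{k\mid(n,N^2)}w(k).
\end{equation}

We claim that
\begin{equation}\label{Sigma}
\Sigma:=\sum_{n\mid N^\infty}\frac{w(n)}n\ll\frac{I+\log N}N.
\end{equation}
The terms with $n\leq C_0N$ contribute at most $I/N$. By \eqref{upper}, those with $C_0N<n\leq N^6$ contribute $O(N^{-1}\log N)$. By \eqref{old} and \eqref{upper} we have $w(n)\ll n^{1/4}N$. So the remaining terms contribute
\[
\ll N\cdot N^{-3}\sum_{n\mid N^\infty}n^{-1/4}\leq N^{-2}\,7^{\omega(N)}\ll N^{-1}.
\]
This proves \eqref{Sigma}.

Rankin's theorem \cite{Rankin} gives a constant $\kappa_N>0$ such that, for every form $f=\sum a(n)e^{2\pi inz/N}$ in $S_2(\Gamma(N))$,
\[
\lim_{s\to1^+}(s-1)\sum_n|a(n)|^2n^{-1-s}=\kappa_N\|f\|^2.
\]
Let $b\mid N$, and compute $w$ with a basis of eigenvectors of $U$. The basis vectors in $V_b$ have coefficients only at multiples of $b$, and the other ones have none there. Using \eqref{factor} we get
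\[
\frac{\dim V_b}{\dim V}=\lim_{s\to1^+}\frac{\sum_{b\mid n}w(n)n^{-s}}{\sum_nw(n)n^{-s}}=\frac1\Sigma\sum_{b\mid n\mid N^\infty}\frac{w(n)}n.
\]

Now let $k\mid N^2$ with $k\leq C_0N$, and take $b=(k,N)\geq\sqrt k$. The last identity and Lemma~\ref{unipotent} give $w(k)/k\ll N^\eps k^{-1/12}\Sigma$. By \eqref{Sigma},
\[
w(k)\ll N^{-1/12+\eps}(I+\log N).
\]
The lemma follows from this and \eqref{old}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proparch}\,\eqref{arch2}]
We split the sum in \eqref{lower} according to the size of $n_2$.

The number of $n_1\mid N^\infty$ with $n_1\leq C_0N$ is at most
\[
(C_0N)^\eps\prod_{\ell\mid N}(1-\ell^{-\eps})^{-1}\ll N^{2\eps}.
\]
By \eqref{factor} and Lemma~\ref{smooth}, the terms with $n_2\leq N^{1/24}$ therefore contribute $O(N^{-1/30}(I+\log N))$.

For the other terms we use the classical inequality (cf.~\cite[Ch.~0]{HT})
\[
\sum_{n\leq X}\theta(n)\log n\leq\sum_{n\leq X}\theta(n)\sum_{\ell^k\leq X/n}(k+1)^2\log\ell^k\ll X\sum_{n\leq X}\frac{\theta(n)}n,
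\]
whose last step is Chebyshev's estimate. Take $X=C_0N/n_1$, multiply by $w(n_1)$ and sum over $n_1$. This gives
\[
\sum_{n\leq C_0N}w(n)\log n_2\ll I.
\]
So the terms with $n_2>N^{1/24}$ contribute $O(I/\log N)$. Altogether
\[
1\ll\frac I{\log N}+N^{-1/30}(I+\log N),
\]
and $I\gg\log N$ for large $N$.
\end{proof}

\section{The finite places and Hecke recurrence.}\label{finite}

Let $a\in\Qb$ be the invariant of an elliptic curve without complex multiplication. In particular $a\neq0,1728$.

\begin{prop}\label{propfinite}
For every $\eps>0$ there is a constant $C$, depending only on $a$, $p$ and $\eps$, such that
\[
\sum_{\ell}\int\log^+|j-a|_\ell^{-1}\,d\nu_\ell(\beta)\leq2\eps\log N+C
\]
for all $N\geq7$ prime to $p$ and all balanced $\beta$. The sum is over all primes $\ell$.
\end{prop}

We denote by $D_\ell(\rho)$ the open disc $|j-a|_\ell<\rho$ in the Berkovich line. By a \emph{system of radii} we mean a family of numbers $\rho_\ell\in(0,1]$, indexed by the primes, with $\rho_\ell=1$ for almost all $\ell$. We shall prove that the measures cannot come too close to $a$, and that the part which does come close is small.

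\subsection{A disc without mass.}

\begin{lem}\label{split}
There is a system of radii, depending only on $a$, such that
\[
\nu_\ell(\beta)\bigl(D_\ell(\rho_\ell|N|_\ell^2)\bigr)=0
\]
for all $\ell$, all $N\geq7$ and all $\beta\geq0$.
\end{lem}
\begin{proof}
By \ref{M5}, it is enough to show that the covering $X(N)\to\PP^1$ is trivial over every closed disc of centre $a$ and radius less than $\rho_\ell|N|_\ell^2$. For this it suffices to find an elliptic curve with invariant $j$ over that disc whose $N$-torsion is constant. Let $\cO$ be the ring of integers of $\CC_\ell$.

\emph{Assume first that $|a|_\ell\leq1$.} The curve
\[
\mathcal E:\quad Y^2+XY=X^3-\frac{36}{j-1728}X-\frac1{j-1728}
\]
has invariant $j$ and discriminant $j^2/(j-1728)^3$. Its fibre at $a$ has good reduction over $\cO$. After a constant change of coordinates, there is thus a nonzero $b\in\cO$ such that $\mathcal E$ has coefficients in $\cO[[(j-a)/b]]$ and unit discriminant. If $a$ and $a-1728$ are units, no change is needed and we take $b=1$. Put $\rho_\ell=|b|_\ell$.

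Let $c\in\cO$ with $0<|c|_\ell<1$, and restrict $\mathcal E$ to the ring of restricted power series $R=\cO\langle s\rangle$ by setting $j=a+bN^2cs$. Modulo $N^2c$ the curve is constant. Let $P$ be an $N$-torsion point of the fibre at $a$. By smoothness there is $\widetilde P\in\mathcal E(R)$ congruent to $P$ modulo $N^2c$, and equal to $P$ at $s=0$. Then $N\widetilde P$ lies in the formal group, with parameter in $N^2csR$. Multiplication by $N$ in the formal group is given by a series $NZ+Z^2G(Z)$ with $G\in R[[Z]]$. Hence
\[
\frac{[N](Ncu)}{N^2c}=u+c\,u^2G(Ncu),
\]
and this defines a bijection of $sR$, by the contraction principle. Subtracting a point of the formal group from $\widetilde P$, we obtain an $N$-torsion section through $P$. So the $N$-torsion is constant over the disc.

\emph{Assume now that $|a|_\ell>1$.} Take $b=1$ and $\rho_\ell=1$, and use the Tate curve. On $D_\ell(1)$ its parameter $q(j)$ has constant absolute value, so that $q(j)/q(a)\in1+(j-a)\cO[[j-a]]$. Over $R$ this quotient lies in $1+N^2csR$. The preceding computation, in the formal multiplicative group, shows that it is an $N$-th power. So the $N$-torsion is again constant.
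\end{proof}

\subsection{Recurrence.}
Write $H_r=H_{p,r}$. This correspondence has degree $n_r=(p+1)p^{2r-1}$. On the $j$-line it induces the correspondence of cyclic isogenies of degree $p^{2r}$, which we also denote by $H_r$.

\begin{lem}\label{amplifier}
For every $\eps>0$ there is $k$, depending only on $p$ and $\eps$, such that for every $N$ prime to $p$ the eigenvalues of $\sum_{r=1}^kH_r^2/n_r$ on $S_2(\Gamma(N))$ are at least $1/\eps$.
\end{lem}
\begin{proof}
Counting paths in the $(p+1)$-regular tree gives
\begin{align*}
H_1^2&=H_2+(p-1)H_1+p(p+1),\\
H_1H_r&=H_{r+1}+(p-1)H_r+p^2H_{r-1}\qquad(r\geq2).
\end{align*}
On an eigenform, let $\lambda$ be the eigenvalue of $T_p$ and $p^ru_r$ that of $H_r$. Put $u_0=1+1/p$. With \eqref{H1} we find
\[
u_1=\xi+1-1/p,\qquad u_{r+1}=\xi u_r-u_{r-1}\quad(r\geq1),
\]
where $\xi=|\lambda|^2/p-2$ lies in $[-2,2]$. For any $\xi\in[-2,2]$ the characteristic roots of this recurrence have modulus one. As $u_0\neq0$, the sequence $(u_r)$ does not tend to zero. The continuous functions $\sum_{r=1}^ku_r^2$ of $\xi$ therefore increase to infinity, and they do so uniformly by Dini's theorem. Since $n_r\leq2p^{2r}$, the lemma follows.
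\end{proof}

\begin{lem}\label{recurrence}
For every $\eps>0$ there is a system of radii, depending only on $a$, $p$ and $\eps$, such that
\[
\nu_\ell(\beta)\bigl(D_\ell(\rho_\ell)\bigr)\leq\eps
\]
for all $\ell$, all $N$ prime to $p$ and all balanced $\beta$.
\end{lem}
\begin{proof}
We may assume that $\eps$ is rational. Let $k$ be as in Lemma~\ref{amplifier}, and let $\Phi_n$ be the modular polynomial of level $n$. In the absence of complex multiplication, the algebraic numbers $\Phi_{p^{2s}}(a,a)$, for $1\leq s\leq2k$, are not zero. For almost all $\ell$ they are units and $a$ is integral. So we can choose a system of radii such that none of these polynomials vanishes on $D_\ell(\rho_\ell)\times D_\ell(\rho_\ell)$, over any valued extension of $\CC_\ell$.

Let $F$ be a continuous function on $\PP^1_\ell$, with $0\leq F\leq1$, which vanishes outside $D_\ell(\rho_\ell)$. Take two distinct cyclic subgroups of an elliptic curve, with orders among $p^2,p^4,\dots,p^{2k}$. The two quotients are related by a cyclic isogeny of degree $p^{2s}$ with $1\leq s\leq2k$. So they cannot both have their invariant in $D_\ell(\rho_\ell)$. Therefore
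\begin{equation}\label{disjoint}
\sum_{r=1}^kH_rF\leq1.
\end{equation}

Fix $r$, and write the double coset which defines $H_r$ as a disjoint union of cosets $\Gamma(N)\gamma_i$, for $1\leq i\leq n_r$. Let $\pi$ and $\pi_i$ be the maps $X(Np^{2r})\to X(N)$ induced by $z\mapsto z$ and $z\mapsto\gamma_iz$. Up to a constant, $H_r\circ\iota\circ\pi=\sum_i\iota\circ\pi_i$. The endomorphism $H_r$ is symmetric, and it commutes with $\beta$ because it is a polynomial in $H_1$. By \ref{M2},
\[
\mu_\ell(\iota\pi,H_r^2\beta)\leq n_r\sum_i\mu_\ell(\iota\pi_i,\beta).
\]
We integrate $F\circ j\circ\pi$ against both sides and apply \ref{M3}. As correspondences on $X(N)$, we have $\pi_*\pi^*=\deg\pi$ and $\sum_i\pi_{i*}\pi^*=\deg\pi\cdot H_r$. We obtain
\[
\frac1{n_r}\int F\,d\nu_\ell(H_r^2\beta)\leq\int H_rF\,d\nu_\ell(\beta).
\]

By Lemma~\ref{amplifier} we have $\bigl(\sum_{r=1}^kH_r^2/n_r-1/\eps\bigr)\beta\geq0$. Summing over $r$, and using \ref{M1} and \eqref{disjoint}, we get
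\[
\frac1\eps\int F\,d\nu_\ell(\beta)\leq\int\sum_{r=1}^kH_rF\,d\nu_\ell(\beta)\leq1.
\]
We conclude by letting $F$ increase to the characteristic function of the disc.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propfinite}]
Take the minimum of the systems of radii given by Lemmas~\ref{split} and~\ref{recurrence}. Outside $D_\ell(\rho_\ell)$ the integrand is at most $\log\rho_\ell^{-1}$. Inside this disc, whose mass is at most $\eps$, the integrand is almost everywhere at most $\log\rho_\ell^{-1}+2\log|N|_\ell^{-1}$. The integral at $\ell$ is therefore at most
\[
\log\rho_\ell^{-1}+2\eps\log|N|_\ell^{-1}.
\]
Summing over $\ell$ gives the result, with $C=\sum_\ell\log\rho_\ell^{-1}$.
\end{proof}

\section{The Mahler formula and the growth of heights.}\label{conclusion}

\subsection{An auxiliary function.}

By the Riemann--Roch theorem there is a nonzero rational function $t$ on $X(m)$, defined over $\Qb$, which vanishes at every cusp and whose only pole is the point $\tau$. Let $k_0\geq1$ be the order of this pole.

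The function $t$ is integral over $\Qb[(j-j(\tau))^{-1}]$. After multiplying it by a nonzero integer, we may assume that it is integral over $\overline\ZZ[(j-j(\tau))^{-1}]$. Define
\[
G_v(j)=\sum_a\log^+|j-a|_v^{-1},
\]
where $a$ runs through the $D$ conjugates of $j(\tau)$ over $\QQ$. There are constants $k_1\geq1$ and $C_1$ such that every Galois conjugate $t^\sigma$ satisfies
\begin{align}
\log|t^\sigma|_\ell&\leq k_1G_\ell(j)\qquad\text{for every prime }\ell,\label{tfinite}\\
\log|t^\sigma|_\infty&\leq k_1G_\infty(j)-\frac1m\log^+|j|+C_1.\label{tarch}
\end{align}
The first inequality follows from the equation of integral dependence. The second follows by compactness, because $t^\sigma$ vanishes at each cusp of $X(m)$, where $j$ has a pole of order $m$. The constants $k_0$, $k_1$, $C_1$ and $D$ depend only on $\tau$ and $m$.

\subsection{Proof of Theorem~\ref{Theorem1}.}

We may assume that $\alpha\neq0$, and we normalise it so that $\tr(\alpha)=1$. We view $t$ as a function on $X(N)$. Since $j(\tau)\neq0,1728$, its poles are the points $y$ of the statement, each of order $k_0$. Its zeros have nonnegative height. Thus
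\[
h_\alpha({\rm div}\,t)\geq-k_0\sum_yh_\alpha(y).
\]

We evaluate the left hand side by \ref{M6}, and bound the integrands by \eqref{tfinite} and \eqref{tarch}. These bounds depend only on $j$, and not on $\sigma$. With the balanced element $\beta$ of Lemma~\ref{balance}, we therefore obtain
\[
k_0\sum_yh_\alpha(y)\geq\frac1m\int\log^+|j|\,d\nu_\infty(\beta)-k_1\sum_v\int G_v\,d\nu_v(\beta)-C_1.
\]
No conjugate of $j(\tau)$ is the invariant of a curve with complex multiplication. So Propositions~\ref{proparch} and~\ref{propfinite} apply, and for $N$ large they give
\[
k_0\sum_yh_\alpha(y)\geq\Bigl(\frac{c_1}m-2k_1D\eps\Bigr)\log N-C_2,
\]
where $C_2$ depends only on $\tau$, $m$, $p$ and $\eps$. We choose $\eps=c_1/(4mk_1D)$. The theorem follows, with $c=c_1/(4mk_0)$.\qed

\end{document}
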